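\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{booktabs,tabularx}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathcal R}
\newcommand{\calC}{\mathcal C}
\newcommand{\calF}{\mathcal F}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\E}{\mathbb E}
\newcommand{\pos}[1]{\left(#1\right)_+}
\title{A $2.42$-Approximation Algorithm for\\ Metric Data Placement and Matroid Median}
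\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $2.42$-approximation algorithm for
metric data placement with arbitrary demands, installation costs, and site
capacities. The best previous factor was $1+2e\approx6.44$. The result holds
more generally for matroid median with opening costs, where the best previous
factors were $8$ and, without opening costs, $7.081$. The algorithm is an
ascending auction and solves no linear program. Clients jointly buy a facility
once their offers reach its price, and the purchase evicts the cheapest
facility of the circuit it creates. Since prices never fall, inequalities
from earlier rounds remain valid, and a suitable average of them bounds the
final cost against the natural LP relaxation. The integrality gap of that
relaxation therefore lies between $2$ and $2.416$.
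\end{abstract}

\section{Introduction}\label{sec:intro}

A content delivery network or a distributed cache must decide which resources
to keep at which sites. Additional copies bring a resource closer to its users,
but each copy costs money and takes up space that another resource could use.
The \emph{data placement problem} of Baev and Rajaraman \cite{BR01} models this
decision. Sites lie in a metric space and have limited capacities. One seeks a
placement that minimizes the cost of installing the copies plus the
demand-weighted distance from the clients to their nearest copies.

Each resource alone poses a facility location problem, for which very good
approximations are known. The difficulty lies in the capacities, of which there
is one per site and none may be exceeded. Together they form a partition
matroid, so data placement is a special case of \emph{matroid median}, in which
the open facilities must be independent in a given matroid.

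\subsection{Related Work}

\paragraph{Facility location and $k$-median.}
The greedy algorithm of Jain, Mahdian, Markakis, Saberi, and Vazirani
\cite{JMMSV03} opens a facility when the growing offers of the clients cover
its cost. Offers of the discounted form $\pos{v-\gamma d}$ with $\gamma>1$ were
used by Charikar et al.\ \cite{CCGGLW26} for $k$-means and by Buhai et al.\
\cite{Buhai26} for $k$-median. For $k$-median, which is matroid median with a
uniform matroid, the factor $2+\varepsilon$ \cite{CGLSS25} has recently been
lowered below $2$ \cite{Buhai26,Byrka26}. A preprint of OpenAI \cite{OAI26}
reaches $1+2/e+\varepsilon$, matching the hardness bound of \cite{JMS02}. This
line of work opens a few extra facilities and then removes them by arguments
designed for a single cardinality constraint. We know of no extension to
matroids. With exactly $k$ facilities, the standard LP has integrality gap at
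least $2$ (see \cite{LS16}), and the best upper bound we know of is $3$
\cite{ARS03}.

\paragraph{Auctions and exchange algorithms.}
Ascending auctions are a classical tool for assignment problems
\cite{DGS86,Bertsekas88}. Inserting an element and discarding the cheapest
element of the resulting circuit is a standard step in streaming submodular
maximization \cite{CK15,CGQ15}. Auctions have also been developed for matroid
intersection \cite{BT25,HK26,Terao26}. Our prices have the same form as the
induced prices used by Terao \cite{Terao26}.

\paragraph{Approximation algorithms for data placement.}
The factor $20.5$ of \cite{BR01} was reduced to $10$ by Baev, Rajaraman, and
Swamy \cite{BRS08}. Krishnaswamy et al.\ \cite{KKNSS11} introduced matroid
median. Swamy \cite{Swamy16} gave an $8$-approximation for it and observed that
it contains data placement. Krishnaswamy, Li, and Sandeep \cite{KLS18} obtained
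$7.081$ for the version without opening costs. The closest earlier work is that
of Etesami \cite{Etesami26}, who obtained $1+2e$ for data placement by rounding
the LP through a network of metric balls. All of these algorithms round an LP
solution. A combinatorial $3$-approximation is known for homogeneous demands
\cite{Etesami20}, and \cite{Etesami26} raises the question of a combinatorial
algorithm for the general model. Table~\ref{tab:comparison} lists these results.

\begin{table}[t]
\centering
\caption{Approximation factors for data placement and matroid median}
\label{tab:comparison}
\vspace{2pt}
\small
\begin{tabularx}{\linewidth}{@{}lcX@{}}
\toprule
\textbf{Reference} & \textbf{Ratio} & \textbf{Setting and technique}\\
\midrule
Baev and Rajaraman \cite{BR01} & $20.5$ & Data placement; LP rounding.\\
Baev et al.\ \cite{BRS08} & $10$ & Data placement; LP rounding.\\
Swamy \cite{Swamy16} & $8$ & Matroid median; LP rounding.\\
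Krishnaswamy et al.\ \cite{KLS18} & $7.081$ & Matroid median, no opening costs; LP rounding.\\
Etesami \cite{Etesami26} & $1+2e$ & Data placement; LP rounding.\\
Etesami \cite{Etesami20} & $3$ & Homogeneous data placement; greedy.\\
\midrule
\textbf{This work} & $\mathbf{2.42}$ & \textbf{Matroid median; ascending auction.}\\
\bottomrule
\end{tabularx}
\end{table}

\subsection{Our Approach and Contributions}

We show that for every $\varepsilon\in(0,1]$ one can compute, in time
polynomial in the input size and $1/\varepsilon$, a feasible placement $S$ with
\[
C(S)+F(S)\le F(y)+2.416\,C(y)+\varepsilon\LP
\]
for every fractional placement $y$. Here $C$ is the access cost, $F$ is the
installation cost, and $\LP$ is the fractional optimum. The same statement
holds for matroid median with any matroid given by an independence oracle. In
particular, the integrality gap of the standard $k$-median LP is at most
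$2.416$.

The algorithm combines the offers of \cite{JMMSV03}, discounted as in
\cite{CCGGLW26,Buhai26}, with the circuit exchanges described above. It keeps
an independent set of facilities, each held at some bid. To enter the set, a
facility must pay its opening cost and outbid the cheapest facility it could
replace. In each round the clients raise their offers from zero until some
facility can do so. The matroid constraint holds throughout, so no surplus
facilities have to be removed afterwards.

Our main technical contribution is an analysis that tolerates the evictions.
Prices never fall, so the offers made to a facility in \emph{any} round give a
lower bound on its final price. These offers may have been depressed by nearby
facilities that were later evicted, so the choice of round matters. For each
facility we draw a random distance level and take the last relevant round in
which the facility was at least that far from being served. The offers in this
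round pay for all costs of its clients beyond $2.416$ times their distance to
it. Summing over a fractional solution, the prices cancel against the bids. A
deterministic level already gives the factor $3+\varepsilon$
(Remark~\ref{rem:three}).

No bound relative to this LP can be below $2$
(Proposition~\ref{prop:gap}). We do not determine whether $2$ is attainable.

\subsection{Organization}

Section~\ref{sec:formulation} states the problem and reduces it to matroid
median. Section~\ref{sec:auction} describes the auction, and
Section~\ref{sec:charging} bounds its cost in terms of a distribution of
levels. Section~\ref{sec:guarantee} chooses this distribution and proves the
main theorems. Section~\ref{sec:conclusion} lists open problems.

\section{Problem Formulation}\label{sec:formulation}

We use the model of \cite{Etesami26}. An instance consists of a finite metric
space $(V,d)$ of sites and a nonempty set $\R$ of resources. Site $j$ has an
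integer capacity $b_j\ge0$, and $\sum_jb_j\ge|\R|$. A copy of resource $\ell$
at site $j$ costs $f_{j\ell}\ge0$, and site $i$ has demand $w_{i\ell}\ge0$ for
resource $\ell$. All data are rational. A \emph{feasible placement}
$S=(S_\ell)_{\ell\in\R}$ consists of nonempty sets $S_\ell\subseteq V$ such
that each site $j$ lies in at most $b_j$ of them. Its access and installation
costs are
\[
C(S)=\sum_{i,\ell}w_{i\ell}\,d(i,S_\ell),\qquad
F(S)=\sum_{\ell}\sum_{j\in S_\ell}f_{j\ell},
\]
and $\OPT$ is the least value of $C(S)+F(S)$. We write $\pos{a}=\max\{a,0\}$,
and $d(i,A)=\min_{j\in A}d(i,j)$ with $d(i,\varnothing)=\infty$.

\subsection{Fractional Relaxation}

A \emph{fractional placement} is a vector $y\in[0,1]^{V\times\R}$ with
$\sum_\ell y_{j\ell}\le b_j$ for all $j$ and $\sum_jy_{j\ell}\ge1$ for all
$\ell$. Its costs are $F(y)=\sum_{j,\ell}f_{j\ell}y_{j\ell}$ and
\[
C(y)=\min\Big\{\sum_{i,j,\ell}w_{i\ell}d(i,j)x_{ij\ell}:\
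\sum_jx_{ij\ell}=1,\ 0\le x_{ij\ell}\le y_{j\ell}\Big\}.
\]
The least value of $C(y)+F(y)$ is denoted by $\LP$, and $\LP\le\OPT$. This is
the relaxation used in \cite{Etesami26}.

\subsection{Reduction to Matroid Median}

A \emph{matroid median} instance has a nonempty set $\calC$ of clients with
weights $w_i>0$, a set $\calF$ of facilities with costs $f_j\ge0$, a
pseudometric $d$ on $\calC\cup\calF$, and a matroid on $\calF$ with rank
function $\rk$ and rank $k\ge1$. Loops can be deleted, so we assume that there
are none. The goal is to find an independent set $S$ minimizing $C(S)+F(S)$,
where
\[
C(S)=\sum_{i\in\calC}w_id(i,S),\qquad F(S)=\sum_{j\in S}f_j.
\]
A \emph{fractional solution} is a vector $y\ge0$ with $\sum_jy_j\ge1$ and
$\sum_{j\in A}y_j\le\rk(A)$ for all $A\subseteq\calF$. We put
$F(y)=\sum_jf_jy_j$ and
\begin{equation}\label{eq:Cy}
C(y)=\min\Big\{\sum_{i,j}w_id(i,j)x_{ij}:\ \sum_jx_{ij}=1,\ 0\le x_{ij}\le y_j\Big\},
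\end{equation}
and define $\OPT$ and $\LP$ as before. The following reduction is Swamy's
\cite{Swamy16}, adjusted so that resources without demand are also installed.

\begin{lemma}\label{lem:reduction}
From a data placement instance with optimum $\OPT$, one can construct in
polynomial time a matroid median instance with the following properties.
\begin{enumerate}
\item[(a)] Every fractional placement $y$ gives a fractional solution with
opening cost $F(y)$ and access cost at most $C(y)$.
\item[(b)] Every independent set of cost at most $3\OPT$ gives a feasible
placement of the same cost.
\end{enumerate}
\end{lemma}

\begin{proof}
Create a layer $V\times\{\ell\}$ for each resource. For each site $j$ with
$b_j\ge1$, put a facility of cost $f_{j\ell}$ at $(j,\ell)$. A set is
independent if it contains at most $b_j$ of the facilities $(j,\cdot)$ for each
$j$. If resource $\ell$ has some demand, its layer carries the metric $d$ and a
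client of weight $w_{i\ell}$ at $(i,\ell)$ whenever $w_{i\ell}>0$. Otherwise,
all distances within the layer are zero and it carries one client of weight
$1$.

Let $D$ be the diameter of $V$, let $w_{\min}$ be the least client weight, and
let $W=\sum_{j,\ell}f_{j\ell}+D\sum_{i,\ell}w_{i\ell}$, so that $W\ge\OPT$.
Place different layers at distance $D+(3W+1)/w_{\min}$. This defines a
pseudometric.

For (a), assign each client within its own layer. For (b), an independent set
that misses a layer costs more than $3W$. One that meets every layer is a
feasible placement, and each client has a nearest facility in its own layer.
\end{proof}

Until Theorem~\ref{thm:main} we work with a matroid median instance.

\section{The Ascending Auction}\label{sec:auction}

The auction has two parameters, a discount $\gamma\ge1$ and an increment
$\delta>0$. Its state is an independent set $S$, initially empty, together with
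a \emph{bid} $\pi_s>0$ for each $s\in S$. We write $\pi(S)=\sum_{s\in S}\pi_s$.
The bids are only an accounting device and do not enter the objective.

\subsection{Prices, Offers, and Purchases}\label{sec:round}

If $S+j$ is dependent, let $K(S,j)$ be its unique circuit. This circuit
contains $j$ and at least one other element. The \emph{price} of facility $j$
is
\begin{equation}\label{eq:price}
p_j=\begin{cases}
\pi_j,& j\in S,\\
0,& j\notin S\text{ and }S+j\text{ is independent},\\
\min\{\pi_s:s\in K(S,j)-j\},&\text{otherwise}.
\end{cases}
\end{equation}
For $\theta\ge0$, the \emph{offer} to facility $j$ is
\begin{equation}\label{eq:offer}
O_j(\theta)=\sum_{i\in\calC}w_i\pos{\min\{\theta,d(i,S)\}-\gamma\,d(i,j)}.
\end{equation}
This function of $\theta$ is continuous, nondecreasing, and zero at $\theta=0$.
It vanishes identically if $j\in S$.

A \emph{round} finds the least $\theta$ at which some facility $j$ satisfies
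\begin{equation}\label{eq:buy}
O_j(\theta)=f_j+p_j+\delta.
\end{equation}
One such facility, necessarily outside $S$, is \emph{purchased}: it joins $S$
with the bid $\pi_j=p_j+\delta$. If this creates a circuit, an element
attaining the minimum in \eqref{eq:price} is \emph{evicted}, which restores
independence. An evicted facility may be purchased again later.

If \eqref{eq:buy} has no solution for any $j$, the auction stops and returns
$S$. In this case $S\ne\varnothing$, since offers are unbounded when $S$ is
empty.

\begin{lemma}\label{lem:prices}
A purchase increases $\pi(S)$ by exactly $\delta$ and decreases no price.
Moreover, in every state, every fractional solution $y$ satisfies
$\sum_jy_jp_j\le\pi(S)$.
\end{lemma}

\begin{proof}
A purchase of $j$ adds the bid $p_j+\delta$. Either $p_j=0$ and nothing is
evicted, or a bid equal to $p_j$ is removed. This proves the first claim.

For $\tau>0$, let $S^\tau=\{s\in S:\pi_s\ge\tau\}$. In each of the three cases
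of \eqref{eq:price},
\begin{equation}\label{eq:span}
p_j\ge\tau\quad\Longleftrightarrow\quad j\in\spn(S^\tau).
\end{equation}
Suppose that a purchase evicts an element $s\in S^\tau$. All other elements of
the circuit, including the new one, have bids at least $\pi_s\ge\tau$. Hence
$s$ is spanned by the new set $S^\tau$. Thus $\spn(S^\tau)$ never shrinks, and
by \eqref{eq:span} no price decreases. Finally,
\[
\sum_jy_jp_j=\int_0^\infty\sum_{j\in\spn(S^\tau)}y_j\,d\tau
\le\int_0^\infty|S^\tau|\,d\tau=\pi(S).\qedhere
\]
\end{proof}

\subsection{Profiles of the Surviving Purchases}\label{sec:profiles}

The \emph{profile} of a round is the function $v=\min\{\theta,d(\cdot,S)\}$ on
$\calC\cup\calF$, where $S$ is the set at the start of the round and $\theta$
is the value chosen in \eqref{eq:buy}. The profile of the stopping round is
$v=d(\cdot,S)$.

Fix any round, and let $S,\pi,p$ describe the state at its start. List the
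elements of $S$ as $s_1,\dots,s_q$ in the order of their most recent purchases.
For $t\le q$, let $v_t$ be the profile of the round in which $s_t$ was last
purchased. Let $v_{q+1}$ be the profile of the fixed round. The next lemma is
all that we need to know about the history of the auction.

\begin{lemma}\label{lem:profiles}
The functions $v_1,\dots,v_{q+1}$ are finite, nonnegative, and $1$-Lipschitz.
They satisfy
\begin{align}
v_{t'}&\le d(\cdot,s_t)&&(1\le t<t'\le q+1),\label{eq:later}\\
\sum_iw_i\pos{v_t(i)-\gamma d(i,s_t)}&=f_{s_t}+\pi_{s_t}&&(1\le t\le q),\label{eq:paid}\\
\sum_iw_i\pos{v_t(i)-\gamma d(i,j)}&\le f_j+p_j+\delta&&(1\le t\le q+1,\ j\in\calF).\label{eq:certificate}
\end{align}
\end{lemma}

\begin{proof}
The distance to a set is $1$-Lipschitz, and so is its truncation at $\theta$.
Facility $s_t$ has not been evicted since its last purchase, which gives
\eqref{eq:later}. Its bid has not changed since then, so \eqref{eq:buy} gives
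\eqref{eq:paid}. By the minimality of $\theta$, or by the stopping rule,
\eqref{eq:certificate} holds with the prices at the start of the round that
produced $v_t$. By Lemma~\ref{lem:prices}, the current prices are at least as
large.
\end{proof}

\section{Charging the Cost}\label{sec:charging}

We keep the notation of Section~\ref{sec:profiles}. Call
$\pos{v_t(i)-\gamma d(i,s_t)}$ the \emph{payment} of client $i$ for $s_t$, and
define its \emph{charge} by
\[
\chi(i)=v_{q+1}(i)+\sum_{t=1}^q\pos{v_t(i)-\gamma d(i,s_t)}.
\]
Payments for purchases that were later undone by an eviction are not counted.
By \eqref{eq:paid},
\begin{equation}\label{eq:total}
\sum_iw_i\chi(i)=\sum_iw_iv_{q+1}(i)+F(S)+\pi(S).
\end{equation}

For each facility $j$, we bound the charges by an average over $t$ of the
offers in \eqref{eq:certificate}. The average must be the same for all clients.
We generate it from a random level $Z$ with the following property.

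\begin{definition}\label{def:admissible}
Let $\gamma,\alpha\ge1$. A random variable $Z$ with values in $(0,1]$ is
\emph{$(\gamma,\alpha)$-admissible} if, for all $0\le\sigma\le\rho\le1$ and
$a\ge0$,
\begin{equation}\label{eq:admissible}
\begin{split}
\rho+a-(\gamma-1)\pos{\sigma-a}\le\alpha a
&+\Pr[\sigma<Z\le\rho]\,\pos{\rho+a-\gamma a}\\
&+\E\big[\pos{Z-(1+\gamma)a}\mathbf 1\{Z\notin(\sigma,\rho]\}\big].
\end{split}
\end{equation}
\end{definition}

\begin{lemma}\label{lem:charge}
Let $Z$ be $(\gamma,\alpha)$-admissible. For every facility $j$ there is a
random index $T_j\in\{1,\dots,q+1\}$ such that every client $i$ satisfies
\begin{equation}\label{eq:charge}
\chi(i)\le\alpha\,d(i,j)+\E\pos{v_{T_j}(i)-\gamma d(i,j)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $R=\max_tv_t(j)$ and define
\[
T_j=\max\{t:v_t(j)\ge RZ\}.
\]
Fix a client $i$ and put $a=d(i,j)$. If $i$ makes a positive payment, let $t$
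be the first index at which it does so, and put $r=d(i,s_t)$. Otherwise, put
$t=q+1$ and $r=0$. Write $b=v_t(i)$. We first show that
\begin{equation}\label{eq:telescope}
\chi(i)\le b-(\gamma-1)r.
\end{equation}
This is an equality if $t=q+1$. Otherwise, let $r=r_1,r_2,\dots,r_h$ be the
distances from $i$ to the facilities for which it makes positive payments, in
order. The first payment is $b-\gamma r_1$. By \eqref{eq:later} and
$\gamma\ge1$, the $c$th payment is at most $r_{c-1}-r_c$ for $c\ge2$, and
$v_{q+1}(i)\le r_h$. Summing these bounds gives \eqref{eq:telescope}.

If $R=0$, then $\chi(i)\le b\le v_t(j)+a=a$, and \eqref{eq:charge} follows.
Otherwise, rescale all distances and profiles so that $R=1$. Put
\[
\rho=v_t(j),\qquad
\sigma=\min\Big\{\rho,\ \max_{t'>t}v_{t'}(j)\Big\},
\]
with $\sigma=0$ if $t=q+1$. The Lipschitz property gives $b\le\rho+a$. If
$t\le q$, then \eqref{eq:later} gives $\sigma\le d(j,s_t)\le a+r$. Thus
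$r\ge\pos{\sigma-a}$ in all cases.

If $\sigma<Z\le\rho$, then $T_j=t$, and so $v_{T_j}(i)=b$. For every other
value of $Z$, we have $v_{T_j}(i)\ge v_{T_j}(j)-a\ge Z-a$. With
$\lambda=\Pr[\sigma<Z\le\rho]$, it follows that
\begin{equation}\label{eq:expected}
\E\pos{v_{T_j}(i)-\gamma a}\ge\lambda\pos{b-\gamma a}
+\E\big[\pos{Z-(1+\gamma)a}\mathbf 1\{Z\notin(\sigma,\rho]\}\big].
\end{equation}
The map $b\mapsto b-\lambda\pos{b-\gamma a}$ is nondecreasing. Hence
\eqref{eq:telescope} and the bounds on $b$ and $r$ give
\[
\chi(i)-\lambda\pos{b-\gamma a}
\le\rho+a-(\gamma-1)\pos{\sigma-a}-\lambda\pos{\rho+a-\gamma a}.
\]
By \eqref{eq:admissible}, the right side is at most $\alpha a$ plus the last
term of \eqref{eq:expected}. This proves \eqref{eq:charge}.
\end{proof}

\subsection{Bounding the Cost and the Number of Rounds}

Lemma~\ref{lem:charge} applies to every round, not only to the last one. It
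therefore also keeps the bids bounded, which forces the auction to stop.

\begin{lemma}\label{lem:cost}
Suppose that a $(\gamma,\alpha)$-admissible random variable exists. Then the
auction with discount $\gamma$ stops after at most $k^2+\alpha k\LP/\delta$
purchases. For every fractional solution $y$, the returned set satisfies
\begin{equation}\label{eq:costbound}
C(S)+F(S)\le F(y)+\alpha C(y)+k\delta.
\end{equation}
\end{lemma}

\begin{proof}
Fix any round, and let $x$ attain the minimum in \eqref{eq:Cy}. Multiply
\eqref{eq:charge} by $w_ix_{ij}$ and sum over $i$ and $j$. Using
$x_{ij}\le y_j$, then \eqref{eq:certificate}, and then Lemma~\ref{lem:prices}
together with $\sum_jy_j\le k$, we obtain
\begin{align*}
\sum_iw_i\chi(i)
&\le\alpha C(y)+\sum_jy_j\,\E\sum_iw_i\pos{v_{T_j}(i)-\gamma d(i,j)}\\
&\le\alpha C(y)+\sum_jy_j(f_j+p_j+\delta)\\
&\le\alpha C(y)+F(y)+\pi(S)+k\delta.
\end{align*}
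The term $\pi(S)$ cancels against the same term in \eqref{eq:total}, leaving
\begin{equation}\label{eq:invariant}
\sum_iw_iv_{q+1}(i)+F(S)\le F(y)+\alpha C(y)+k\delta.
\end{equation}
In the stopping round, this is \eqref{eq:costbound}.

In a round with a purchase, \eqref{eq:offer} and \eqref{eq:buy} show that the
new bid is at most $\sum_iw_iv_{q+1}(i)$. Taking $y$ optimal in
\eqref{eq:invariant}, we see that no bid ever exceeds $\alpha\LP+k\delta$.
After $N$ purchases, Lemma~\ref{lem:prices} therefore gives
$N\delta=\pi(S)\le k(\alpha\LP+k\delta)$.
\end{proof}

\begin{remark}\label{rem:three}
The constant $Z=1$ is $(1,3)$-admissible. Indeed, for $\gamma=1$ the last two
terms of \eqref{eq:admissible} sum to at least $1-2a$, and the left side is at
most $1+a$. Undiscounted offers thus give $C(S)+F(S)\le F(y)+3C(y)+k\delta$.
\end{remark}

\section{Choosing the Level Distribution and Approximation Guarantee}
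\label{sec:guarantee}

It remains to exhibit a better admissible level. From now on,
\[
\gamma=\frac95,\qquad\alpha=\frac{302}{125}=2.416.
\]

\begin{lemma}\label{lem:level}
Let $U$ be uniform on $[1/4,1]$. Then $Z=\max\{U,2/5\}$ is
$(\gamma,\alpha)$-admissible.
\end{lemma}

\begin{proof}
The variable $Z$ has an atom of mass $1/5$ at $2/5$ and density $4/3$ on
$(2/5,1]$. In particular,
\[
\E Z=\frac{16}{25},\qquad
\E\pos{Z-u}=\frac23(1-u)^2\quad\text{for }\frac25\le u\le1.
\]
Substitute $u=(1+\gamma)a=14a/5$. Then $(\gamma-1)a=2u/7$,
$(\alpha-1)a=177u/350$, and $(\alpha-\gamma)a=11u/50$. With
$\lambda=\Pr[\sigma<Z\le\rho]$ and
\[
\Phi(u)=\lambda\pos{\rho-\frac{2u}7}
+\E\big[\pos{Z-u}\mathbf 1\{Z\notin(\sigma,\rho]\}\big],
\]
inequality \eqref{eq:admissible} becomes
\begin{equation}\label{eq:goal}
\Phi(u)\ge\min\Big\{\rho-\frac{177u}{350},\ \
\rho-\frac{4\sigma}5-\frac{11u}{50}\Big\}\qquad(u\ge0).
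\end{equation}
We use three quadratic polynomials:
\[
Q_1=1-\frac{969}{350}u+\frac{94}{49}u^2,\qquad
Q_2=\frac{17}{25}-\frac{569}{350}u+\frac{48}{49}u^2,\qquad
Q_3=\frac{131}{80}-\frac{177}{50}u+\frac{94}{49}u^2.
\]
They are positive for all $u$, because their discriminants are negative:
\[
\frac{938961-940000}{350^2}<0,\qquad
\frac{323761-326400}{350^2}<0,\qquad
\frac{31329}{2500}-\frac{6157}{490}<0.
\]

\medskip\noindent\emph{Case 1: $\rho<2/5$.}
Here $\lambda=0$, and
\[
\Phi(u)=\E\pos{Z-u}\ge\E\big[(Z-u)\mathbf 1\{Z>5/8\}\big]
=\frac{13}{32}-\frac u2\ge\rho-\frac{177u}{350}.
\]

\medskip\noindent\emph{Case 2: $\sigma<2/5\le\rho$.}
Here $\lambda=\Pr[Z\le\rho]=(4\rho-1)/3$. It suffices to prove that
\[
G(u)=\lambda\Big(\rho-\frac{2u}7\Big)+\frac43\int_\rho^1\pos{z-u}dz
-\rho+\frac{177u}{350}
\]
is nonnegative. We have $G(0)=\E\max\{Z,\rho\}-\rho\ge0$. Moreover, $G$ is
affine on $[0,\rho]$ and increasing on $[1,\infty)$. So only $u\in[\rho,1]$
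needs to be checked. There the integral term equals $\frac23(1-u)^2$, and
expanding gives
\[
3G(u)=\Big(2\rho-1-\frac{2u}7\Big)^2+Q_1>0.
\]

\medskip\noindent\emph{Case 3: $2/5\le\sigma\le\rho$.}
Put $\eta=\rho-\sigma$, so that $\lambda=4\eta/3$. It suffices to prove that
\[
H(u)=\Phi(u)-\rho+\frac{4\sigma}5+\frac{11u}{50}
\]
is nonnegative. For $u\ge7\rho/2$, we have
$H(u)\ge\frac8{25}-\frac{23\rho}{100}>0$. The function $H$ is affine on each of
the intervals $[0,2/5]$, $[\sigma,\rho]$, and $[1,7\rho/2]$. It therefore
remains to check $u=0$, $u\in[2/5,\sigma]$, and $u\in[\rho,1]$.

For $0\le u\le\sigma$,
\[
\Phi(u)=\E\pos{Z-u}+\frac43\int_\sigma^\rho\Big(\rho-\frac{2u}7-(z-u)\Big)dz
=\E\pos{Z-u}+\frac23\eta^2+\frac{20}{21}u\eta.
\]
Since $\rho-\frac45\sigma=\frac15\rho+\frac45\eta\le\frac15+\frac45\eta$, this
gives
\[
H(u)\ge\E\pos{Z-u}+\frac23\eta^2+\frac{20}{21}u\eta
-\frac45\eta-\frac15+\frac{11u}{50}.
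\]
At $u=0$, the right side equals $\frac23(\eta-\frac35)^2+\frac15>0$. For
$u\in[2/5,\sigma]$, three times the right side equals
\[
2\Big(\eta+\frac{5u}7-\frac35\Big)^2+Q_2>0.
\]

Finally, for $u\in[\rho,1]$,
\[
H(u)=\frac43(\rho-\sigma)\Big(\rho-\frac{2u}7\Big)+\frac23(1-u)^2
-\rho+\frac{4\sigma}5+\frac{11u}{50}.
\]
This expression is affine in $\sigma\in[2/5,\rho]$, so we check the two
endpoints. At $\sigma=\rho$, it is at least $\frac{11u}{50}-\frac\rho5\ge0$. At
$\sigma=2/5$,
\[
3H(u)=\Big(2\rho-\frac{23}{20}-\frac{2u}7\Big)^2+Q_3>0.
\]
This proves \eqref{eq:goal} in all cases.
\end{proof}

The random level appears only in the analysis. The increment $\delta$ should be
of order $\varepsilon\LP/k$, and Algorithm~\ref{alg:auction} finds such a value
by doubling, without computing $\LP$. Let $1/\Delta$ be the product of the
denominators of the numbers $f_j$ and $w_id(i,j)$. The cost of every nonempty
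set is then an integer multiple of $\Delta$.

\begin{algorithm}[t]
\caption{Ascending Auction for Matroid Median}
\label{alg:auction}
\begin{algorithmic}[1]
\Require A matroid median instance of rank $k$, and a rational $\varepsilon\in(0,1]$.
\State $\gamma\gets9/5$, \ $\delta\gets\varepsilon\Delta/(4k)$.
\Loop
\State $S\gets\varnothing$.
\Repeat
\State Compute the prices $p_j$ by \eqref{eq:price} and the offers $O_j(\cdot)$ by \eqref{eq:offer}.
\State If no $j$ and $\theta$ satisfy $O_j(\theta)=f_j+p_j+\delta$, \Return $S$.
\State Choose such a pair with $\theta$ least. Add $j$ to $S$ with bid $\pi_j=p_j+\delta$.
\State If $S$ contains a circuit, remove an element of least bid in that circuit.
\Until{this run has made more than $6k^2/\varepsilon$ purchases}
\State $\delta\gets2\delta$.
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:matroid}
Algorithm~\ref{alg:auction} is deterministic. Given an independence oracle, it
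runs in time polynomial in the input size and $1/\varepsilon$. It returns an
independent set $S$ such that, for every fractional solution $y$,
\begin{equation}\label{eq:main}
C(S)+F(S)\le F(y)+2.416\,C(y)+\varepsilon\LP.
\end{equation}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:level}, the conclusions of Lemma~\ref{lem:cost} hold for
every run. If the run with increment $\delta$ is abandoned, then
\[
k^2+\frac{\alpha k\LP}{\delta}>\frac{6k^2}\varepsilon,
\qquad\text{and hence}\qquad
k\delta<\frac{\alpha\varepsilon\LP}5<\frac{\varepsilon\LP}2.
\]
So there are $O(1+\log(1+\LP/\Delta))$ runs, which is polynomial in the input
size. Also, every run after the first has $k\delta<\varepsilon\LP$. If such a
run returns $S$, then \eqref{eq:main} follows from \eqref{eq:costbound}.

Suppose instead that the first run returns $S$. If $S$ has cost zero, then
\eqref{eq:main} is immediate. Otherwise \eqref{eq:costbound} gives
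$\Delta\le\alpha\LP+\Delta/4$, so $\LP\ge\Delta/4$. Again
$k\delta=\varepsilon\Delta/4\le\varepsilon\LP$, and \eqref{eq:main} follows.

Each run has $O(k^2/\varepsilon)$ rounds. In a round, the prices take
$O(k|\calF|)$ oracle calls. Each $O_j$ is piecewise linear with at most
$2|\calC|$ breakpoints, so \eqref{eq:buy} is solved by sorting. The only
numbers kept between rounds are the bids, which are integer multiples of
$\delta$ of size $O(k^2\delta/\varepsilon)$. All numbers thus have polynomial
encoding length.
\end{proof}

\begin{theorem}\label{thm:main}
For every rational $\varepsilon\in(0,1]$, a feasible data placement $S$
satisfying \eqref{eq:main} for every fractional placement $y$ can be computed
deterministically in time polynomial in the input size and $1/\varepsilon$. In
particular, metric data placement and matroid median both have deterministic
polynomial-time algorithms with
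\[
C(S)+F(S)\le2.42\,\LP\le2.42\,\OPT.
\]
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:matroid} with accuracy $\min\{\varepsilon,1/2\}$ to the
instance of Lemma~\ref{lem:reduction}. By part (a) of that lemma, the returned
set satisfies \eqref{eq:main} for every fractional placement $y$, where $\LP$
is now the value of the data placement relaxation. Its cost is thus at most
$3\OPT$, and part (b) turns it into a feasible placement of the same cost. For
the last statement, take $y$ optimal and $\varepsilon=1/250$.
\end{proof}

We close by locating the integrality gap. The lower bound adapts the standard
star example for $k$-median (see \cite{LS16}).

\begin{proposition}\label{prop:gap}
For both data placement and matroid median, the supremum of $\OPT/\LP$ over
instances with $\LP>0$ lies in $[2,\,2.416]$.
\end{proposition}

\begin{proof}
The upper bound follows by letting $\varepsilon\to0$ in \eqref{eq:main}.

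For the lower bound, let $V$ be a star with unit edges and $N+1$ leaves, where
$N\ge2$. Give every site capacity $1$, and let all installation costs be zero.
There are three resources. The first has unit demand at every leaf, and the
other two have no demand. In a feasible placement the first resource occupies
at most $N$ sites. If it occupies the center, two leaves pay $1$ each.
Otherwise some leaf pays $2$. Hence $\OPT\ge2$.

Fractionally, put mass $1/N$ of the first resource at the center and $1-1/N$ at
each leaf. This uses $N$ units of capacity, and the remaining two units are
shared equally between the other resources. The cost is $(N+1)/N$, so
$\OPT/\LP\ge2N/(N+1)$. The first resource alone, with a uniform matroid of rank
$N$, gives the same bound for matroid median.
\end{proof}

\section{Conclusion and Future Directions}\label{sec:conclusion}

An ascending auction approximates metric data placement, and matroid median in
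general, within a factor $2.42$. The matroid enters only through prices that
never fall, and the metric enters only through Lemma~\ref{lem:charge}.

The main open question is whether the integrality gap is exactly $2$.
Proposition~\ref{prop:gap} leaves the interval $[2,2.416]$. In our analysis,
clients of the same facility may need the offers of different rounds, and
\eqref{eq:certificate} lets us average these offers but not add them. We expect
that reaching $2$ will require more than a new choice of $\gamma$ and $Z$, for
instance a way to revise earlier purchases by lowering prices.

A second question is the approximation threshold. Data placement contains
$k$-median: give the $n$ candidate facilities capacity $1$ and all other sites
capacity $0$, and add $n-k$ resources without demand. The hardness bound
$1+2/e$ of \cite{JMS02} therefore applies. Any algorithm that approaches it
must use a lower bound stronger than the natural LP.

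\end{document}
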